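\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{CONJ}[THM]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Dx}{\mathcal D_x}
\newcommand{\Lv}{\mathcal L}
\newcommand{\Gr}{\mathcal G}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}

\title[Rational curves and scalar curvature]{Rational curves on complete K\"ahler manifolds of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

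\begin{abstract}
We prove that a complete K\"ahler manifold with bounded geometry and uniformly positive scalar curvature is covered by rational curves, and we give the optimal upper bound for the infimum of their areas.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about the holomorphic curves whose existence is forced by a lower bound on the scalar curvature of a complete K\"ahler metric.

\subsection{Earlier works}
Yau proved in \cite{Yau74} that a compact K\"ahler surface of positive total scalar curvature is birationally ruled. In higher dimension, Heier and Wong \cite{HW} showed that a projective manifold carrying such a metric is uniruled, by means of the numerical criteria of \cite{MM,BDPP}. Ou's characterization of uniruledness \cite{Ou} extends this to all compact K\"ahler manifolds. Still in the compact case, Tsiamis \cite{Ts} obtained the sharp inequality between the scalar curvature and the $2$-systole.

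A variational approach to the canonical bundle, through extremal holomorphic discs, appeared in OpenAI's proof of Kobayashi's ampleness conjecture \cite{OAI}; see also Iwai's exposition \cite{Iw}. Zhang \cite{Zh} drew from it a sharp Schwarz lemma for volume forms. Li, Sun, Wang and Zhou \cite{LSWZ} used disc functionals to construct rational curves on compact K\"ahler manifolds whose canonical class is not pseudo-effective.

Gromov's conjectures predict that every \emph{complete} manifold of uniformly positive scalar curvature is small in two directions, and in particular that it is swept out by surfaces of bounded area, see \cite{Gr4}. For a K\"ahler metric the natural candidates are rational curves. To our knowledge, the existence of even one such curve was open without compactness. The results above pass through the intersection number $K_M\cdot[\omega]^{n-1}$, which has no meaning on an open manifold.

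\subsection{Positive scalar curvature}
Let $(M,\omega)$ be a connected K\"ahler manifold of dimension $n\geq1$. We write $S=\tr_\omega\Ric$ for its scalar curvature and $\Delta=\tr_\omega\ddb$. Thus $S$ is half the Riemannian scalar curvature. The Fubini--Study form $\ddb\log(1+|z|^2)$ has $S=n(n+1)$ and gives area $2\pi$ to lines. We say that $M$ has \emph{bounded geometry} if it is complete, its curvature tensor is bounded, and its injectivity radius has a positive lower bound.

\begin{THM}\label{THM:uniruled}
Let $(M,\omega)$ be a K\"ahler manifold with bounded geometry. Assume that $\inf S>0$ or, more generally, that $\inf(S+\Delta w)>0$ for some bounded smooth function $w$. Then there is a constant $C$ such that every point of $M$ lies on a rational curve of area at most $C$.
\end{THM}

In particular $M$ is not Stein, and the image of $\pi_2(M)$ in $H_2(M,\R)$ is non-zero. The bound on the injectivity radius cannot be dropped: for $n\geq3$ the space $\C^n$ has a complete K\"ahler metric with bounded curvature and $\inf S>0$, see \S\ref{SS:example}.

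When $M$ is compact, the hypothesis involving $w$ amounts to $\int_M S\,\omega^n>0$. We use it to treat the leaves of compact laminations in Corollary \ref{C:lamination}.

\subsection{The least area of a rational curve}
Our second result is the systolic inequality for complete manifolds. It does not involve the bounds on the geometry, and projective space shows that the constant is optimal.

\begin{THM}\label{THM:systole}
Let $(M,\omega)$ be a K\"ahler manifold with bounded geometry. If $S+\Delta w\geq n(n+1)$ for some bounded smooth function $w$, then
\[
 \inf\Big\{\int_C\omega \ ;\ C\subset M \text{ a rational curve}\Big\}\leq 2\pi .
\]
\end{THM}

\subsection{Non-positive lower bounds}
When the lower bound for $S$ is not positive there may be no rational curve, but there are still large discs. The \emph{Kobayashi indicatrix} $I_x\subset T_xM$ is the set of the vectors $f'(0)$, where $f:\D\to M$ is holomorphic and $f(0)=x$. Following Royden \cite{Ro}, $M$ is \emph{hyperbolic at $x$} if the sets $I_y$ are uniformly bounded for $y$ near $x$.

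\begin{THM}\label{THM:schwarz}
Let $(M,\omega)$ be a complete K\"ahler manifold with bounded curvature.
\begin{enumerate}
 \item\label{I:neg} If $S\geq-n(n+1)$ and $M$ is hyperbolic at $x$, then $\sup_{I_x}h\geq1$ for every positive Hermitian form $h$ on $T_xM$ of determinant one with respect to $\omega$.
 \item\label{I:zero} If $S\geq0$, then $M$ is hyperbolic at no point.
\end{enumerate}
\end{THM}

Item (\ref{I:neg}) says that an ellipsoid $\{h\le c\}$ containing $I_x$ has at least the volume of the unit ball. Equality occurs for complex hyperbolic space. It is a counterpart of Zhang's volume comparison \cite{Zh} for complete manifolds and scalar curvature.

\subsection{A maximum principle for discs}
The three theorems come from a maximum principle in the style of Omori and Yau \cite{Yau75}, which holds on the space of discs centred at a point (Theorem \ref{T:max}).

The second variation that we use is the one of \cite{OAI}. One chooses a holomorphic frame $e_1,\dots,e_n$ of $f^*T_M$ which is orthonormal on the boundary circle, and deforms the disc $f$ along the fields $ze_j$. The resulting formula for the area, Item (\ref{I:LA}) of Proposition \ref{P:levi}, also comes from there. The use of a determinant at the centre, and of a K\"ahler--Einstein potential on $T_xM$, appears in \cite{Zh}.

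Along these deformations, the Nevanlinna characteristic of the Ricci form has for second variation the mean of $S$ over the boundary of the disc. This is why no lower bound on $\Ric$ enters the conclusions. The difficulty is that this characteristic is neither bounded above nor semicontinuous under bubbling. We penalize it by the Green energy of the area measure and by the $L^4$-norm of the derivative. The main point is that the second variation of these penalties grows only linearly with their size (Proposition \ref{P:penalties}).

\subsection{A conjecture}
Our proof gives no value for the constant in Theorem \ref{THM:uniruled}, and the curves of Theorem \ref{THM:systole} need not pass through a prescribed point. We have not been able to prove the following common strengthening.

\begin{CONJ}
If $M$ has bounded geometry and $S\geq n(n+1)$, then every point of $M$ lies on a rational curve of area at most $2\pi$.
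\end{CONJ}

\subsection{Structure of the paper}
Section \ref{S:discs} introduces the functionals and constructs the frames. Section \ref{S:max} proves the maximum principle, and Theorem \ref{THM:schwarz} is deduced from it in Section \ref{S:schwarz}. The injectivity radius plays no role up to that point.

Section \ref{S:bubbles} relates the concentration of area at the centre of a disc to rational curves. Theorems \ref{THM:uniruled} and \ref{THM:systole} are proved in Section \ref{S:positive}.

\section{Holomorphic discs}\label{S:discs}

\subsection{Conventions}
Throughout the paper $(M,\omega)$ is a complete K\"ahler manifold with bounded curvature, and $x$ is a point of $M$. For a real $(1,1)$-form $\alpha=i\sum\alpha_{j\bar k}dz^j\wedge d\bar z^k$ we put $\alpha(u,v)=\sum\alpha_{j\bar k}u^j\bar v^k$. We write $\langle u,v\rangle=\omega(u,v)$ and $|v|^2=\omega(v,v)$. The Ricci form is $-\ddb\log\det(\omega_{j\bar k})$.

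We denote by $\D_r\subset\C$ the disc of radius $r$, by $\D$ the unit disc, and by $d\lambda$ the Lebesgue measure divided by $\pi$. Integrals without a domain are over $\D$. Set
\[
 G(z,\zeta)=\log\left|\frac{1-\bar\zeta z}{z-\zeta}\right|^2,\qquad
 \Gr u(z)=\int G(z,\zeta)u(\zeta)\,d\lambda(\zeta).
\]
The operator $\Gr$ is bounded and self-adjoint on $L^2(\D)$. Suppose that $u$ is continuous on $\overline\D$ and $u_{z\bar z}\in L^2$, and let $\widehat u$ be the harmonic extension of $u_{|\partial\D}$. Then
\begin{equation}\label{E:green}
 \Gr(u_{z\bar z})=\widehat u-u .
\end{equation}

\subsection{Functionals}\label{SS:functionals}
For a holomorphic map $f:\D\to M$ put $p_f=\Gr(|f'|^2)$ and
\[
 A(f)=\int|f'|^2d\lambda,\qquad E(f)=\int p_f\,|f'|^2d\lambda,\qquad N(f)=\int|f'|^4d\lambda .
\]
Note that $\int f^*\omega=2\pi A(f)$. We set $P=A+E$.

Let $\Dx$ be the set of holomorphic discs with $f(0)=x$ and $N(f)<\infty$. Morrey's inequality, applied to the functions $\operatorname{dist}(y,f(\cdot))$, gives
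\begin{equation}\label{E:morrey}
 \operatorname{dist}(f(z),f(\zeta))\leq CN(f)^{1/4}|z-\zeta|^{1/2}.
\end{equation}
Since $M$ is complete, every $f\in\Dx$ extends to a map $\overline\D\to M$ of class $W^{1,4}$.

For a smooth closed real $(1,1)$-form $\alpha$ and $f\in\Dx$, the Nevanlinna characteristic is
\[
 T_\alpha(f)=\int\log\frac1{|z|^2}\ \alpha(f',f')\,d\lambda .
\]
We abbreviate $T_\omega$ to $T$. By (\ref{E:green}), $T_{\ddb w}(f)+w(x)$ is the mean of $w\circ f$ on $\partial\D$. Hence $T_{\ddb w}$ is bounded on $\Dx$ when $w$ is bounded.

We will also use the area profile
\[
 a(s)=\int_{|z|^2<e^{-s}}|f'|^2d\lambda,\qquad s\geq0 .
\]
It satisfies
\begin{equation}\label{E:profile}
 T(f)=\int_0^\infty a(s)\,ds,\qquad E(f)\geq\int_0^\infty a(s)^2ds .
\end{equation}
The first formula is Fubini's theorem. For the second, $E(f)=\int|\partial_{\bar z}p_f|^2d\lambda$ is a Dirichlet integral, so it does not increase when $p_f$ is replaced by its circular mean. That mean has radial derivative $-2a(s)/r$ at $r=e^{-s/2}$.

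\subsection{Interior estimates}
The function $u=|f'|^2$ satisfies $u_{z\bar z}\geq-Cu^2$. By the mean value inequality \cite[Lemma 4.3.2]{MS}, there are constants $\hbar,C>0$, depending only on the curvature bound, such that for every holomorphic $f:\D_r\to M$
\begin{equation}\label{E:heinz}
 \int_{\D_r}|f'|^2d\lambda\leq\hbar\quad\Longrightarrow\quad |f'(0)|^2\leq\frac C{r^2}\int_{\D_r}|f'|^2d\lambda .
\end{equation}
Below, $C_B$ denotes a constant depending only on $B$, on $n$ and on the curvature bound.

\begin{lemma}\label{L:potential}
If $f:\D\to M$ is holomorphic and $P(f)\leq B$, then $p_f\leq C_B$.
\end{lemma}
\begin{proof}
On $\D_r\times\D_r$ we have $G\geq2\log((1-r^2)/2r)$. As $E(f)\leq B$, it follows that $\int_{\D_r}|f'|^2d\lambda\leq\hbar$ for some $r=r(B)$. So $|f'(0)|\leq C_B$ by (\ref{E:heinz}). Both $A$ and $E$ are invariant under the automorphisms of $\D$, whence $(1-|z|^2)|f'(z)|\leq C_B$. Splitting the integral along $|z|=1/2$ gives $p_f(0)\leq C_B+B\log4$. The same invariance gives the bound at every point.
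\end{proof}

\subsection{Frames}
To a holomorphic frame $e=(e_1,\dots,e_n)$ of $f^*T_M$ we attach the Gram matrix $H$, defined by $|\sum c_je_j|^2=c^*Hc$. We write $\nabla$ for the Chern derivative along $\partial_z$.

\begin{prop}\label{P:frame}
Let $f\in\Dx$ with $P(f)\leq B$. Then $f^*T_M$ has a holomorphic frame of class $W^{1,4}$ on $\overline\D$ such that $H=I$ on $\partial\D$ and
\begin{equation}\label{E:frame}
 C_B^{-1}I\leq H\leq C_BI,\qquad \sum_j\int|\nabla e_j|^4d\lambda\leq C_BN(f).
\end{equation}
Moreover,
\begin{equation}\label{E:det}
 (\log\det H)_{z\bar z}=-\Ric(f',f')\qquad\text{and}\qquad \log\det H(0)=T_{\Ric}(f).
\end{equation}
\end{prop}
\begin{proof}
Assume first that $f$ is holomorphic near $\overline\D$, and start from any holomorphic frame. Its Gram matrix factors on $\partial\D$ as $Q^*Q$, where $Q:\overline\D\to\mathrm{GL}_n(\C)$ is smooth and is holomorphic in $\D$. This is the Wiener--Masani factorization, see \cite[Theorem 8.1.1]{PS}. Multiplying the frame by $Q^{-1}$, we get $H=I$ on $\partial\D$.

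For a unit vector $c\in\C^n$, the function $u=\log(c^*Hc)$ vanishes on $\partial\D$ and satisfies $u_{z\bar z}\geq-C|f'|^2$. Thus $u\leq Cp_f\leq C_B$, by (\ref{E:green}) and Lemma \ref{L:potential}. The same argument applies to the dual frame. This proves the first half of (\ref{E:frame}).

Let $\Gamma=H^{-1}\partial_zH$ be the connection matrix, and let $K=\partial_{\bar z}\Gamma$. Up to sign, $K$ is the matrix of the curvature in our frame, so $|K|\leq C_B|f'|^2$. Since $H=I$ along the circle, $z\Gamma$ is Hermitian there. We claim that
\begin{equation}\label{E:cauchy}
 \Gamma(z)=\int\left(\frac{K(\zeta)}{z-\zeta}+\frac{\bar\zeta\,K(\zeta)^*}{1-z\bar\zeta}\right)d\lambda(\zeta).
\end{equation}
Call $\Gamma_0$ the right-hand side. It is continuous on $\overline\D$, and $\Gamma-\Gamma_0$ is holomorphic. For $|z|=1$, the matrix
\[
 z\Gamma_0(z)+\int K^*d\lambda=\int\left(\frac{K(\zeta)}{1-\bar z\zeta}+\frac{K(\zeta)^*}{1-z\bar\zeta}\right)d\lambda(\zeta)
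\]
is Hermitian. Therefore $z(\Gamma-\Gamma_0)-\int K^*d\lambda$ is holomorphic with Hermitian boundary values, and so it is constant. As $z(\Gamma-\Gamma_0)$ vanishes at $0$, the claim follows.

We have $|1-z\bar\zeta|\geq|z-\zeta|$. Formula (\ref{E:cauchy}), together with the Hardy--Littlewood--Sobolev and H\"older inequalities, yields
\[
 \|\Gamma\|_{L^4}\leq C\|K\|_{L^{4/3}}\leq C_B\|f'\|_{L^2}\|f'\|_{L^4}.
\]
This gives the second half of (\ref{E:frame}).

For a general $f$, apply what precedes to $f_r(z)=f(rz)$ with $r<1$. Note that $P(f_r)\leq P(f)$ and $N(f_r)\leq N(f)$. The frames obtained take their values in a fixed compact subset of the frame bundle of $M$, and they are bounded in $W^{1,4}$. A subsequence converges uniformly, as $r\to1$, to a frame along $f$ which satisfies (\ref{E:frame}).

Finally, the first identity of (\ref{E:det}) is the definition of $\Ric$. The second follows from it by (\ref{E:green}).
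\end{proof}

\section{A maximum principle}\label{S:max}

\subsection{Deformations}
By a theorem of Forstneri\v c \cite[Theorem 1.1]{Fo}, the maps $\overline\D\to M$ of class $W^{1,4}$ which are holomorphic in $\D$ form a complex Banach manifold. Its tangent space at $f$ consists of the holomorphic $W^{1,4}$ sections of $f^*T_M$. Evaluation at $0$ is a holomorphic submersion at every $f\in\Dx$, by Proposition \ref{P:frame}. Hence $\Dx$ is a complex submanifold, whose tangent vectors are the sections vanishing at $0$.

For each $f\in\Dx$, fix a frame as in Proposition \ref{P:frame}, and holomorphic curves $t\mapsto f^j_t\in\Dx$ with
\[
 f^j_0=f,\qquad \partial_tf^j_t|_{t=0}=\xi_j:=ze_j\qquad(1\leq j\leq n).
\]
For a functional $F$ on $\Dx$ we put
\[
 \Lv F(f)=\sum_{j=1}^n\partial_t\partial_{\bar t}F(f^j_t)\big|_{t=0}.
\]
In charts of $M$, the maps $t\mapsto f_t^j$ are holomorphic with values in $W^{1,4}$. For a smooth form $\alpha$, the density $\alpha((f^j_t)',(f^j_t)')$ is therefore a smooth function of $t$ with values in $L^2(\D)$. So $\Lv$ applies to $A$, $E$, $N$ and $T_\alpha$, and we may differentiate under the integral sign. At a point where $F$ is maximal we have $\Lv F\leq0$.

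Let $f_t$ be one of these curves, and let $\xi$ be its velocity. If $\alpha$ is closed, it has local potentials, and we get in $\D$, at $t=0$,
\begin{equation}\label{E:commute}
 \partial_t\,\alpha(f_t',f_t')=\partial_z\,\alpha(\xi,f'),\qquad
 \partial_t\partial_{\bar t}\,\alpha(f_t',f_t')=\partial_z\partial_{\bar z}\,\alpha(\xi,\xi).
\end{equation}
In particular the right-hand sides belong to $L^2(\D)$.

\subsection{Second variation}

\begin{prop}\label{P:levi}
Let $f\in\Dx$ and $v=f'(0)$.
\begin{enumerate}
 \item\label{I:LT} $\Lv T_\alpha(f)$ is the mean of $(\tr_\omega\alpha)\circ f$ on $\partial\D$.
 \item\label{I:LU} Let $U$ be a smooth plurisubharmonic function near $v$ in $T_xM$, with complex Hessian $U''$ in an orthonormal basis. Then
 \[
  \Lv\big(U(v)\big)\geq n\left(\det U''(v)\cdot e^{T_{\Ric}(f)}\right)^{1/n}.
 \]
 \item\label{I:LA} $\Lv A(f)=n-\int\Ric(f',f')\,d\lambda$.
\end{enumerate}
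\end{prop}
\begin{proof}
The fields $\xi_j$ vanish at $0$ and are orthonormal on $\partial\D$. So (\ref{I:LT}) follows from (\ref{E:commute}) and (\ref{E:green}).

The map $t\mapsto(f_t^j)'(0)\in T_xM$ is holomorphic, with derivative $e_j(0)$. Thus $\Lv(U(v))$ is the trace of the matrix of $\ddb U$ in the basis $e(0)$. That matrix is semi-positive, with determinant $\det U''\cdot\det H(0)$. The inequality of arithmetic and geometric means and (\ref{E:det}) give (\ref{I:LU}).

By (\ref{E:commute}), $\Lv A=\int(|z|^2\tr H)_{z\bar z}\,d\lambda$. Consider
\[
 u=|z|^2\tr H-n|z|^2-\log\det H .
\]
Then $u_{z\bar z}\in L^2$, and in view of (\ref{E:det}) we have to show that $\int u_{z\bar z}\,d\lambda=0$. Writing
\[
 u=(|z|^2-1)\tr(H-I)+\big(\tr(H-I)-\log\det H\big),
\]
we see that $|u|\leq C\big((1-|z|)\,|H-I|+|H-I|^2\big)$. By the Cauchy--Schwarz inequality along radii, the mean of $|H-I|^2$ on $|z|=r$ is at most
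\[
 C(1-r)\int_{r<|z|<1}|dH|^2d\lambda=o(1-r).
\]
Hence the mean $m(r)$ of $u$ on $|z|=r$ is $o(1-r)$. On the other hand $rm'(r)=2\int_{\D_r}u_{z\bar z}\,d\lambda$ has a limit as $r\to1$. This limit must be zero.
\end{proof}

\subsection{The penalties}

\begin{prop}\label{P:penalties}
We have $\Lv E\leq2nA$ on $\Dx$. Consequently there is a constant $c_0>0$ such that
\[
 \Lv P\leq c_0(1+P).
\]
Moreover, $\Lv N\leq C_B(1+N)$ on the set where $P\leq B$.
\end{prop}
\begin{proof}
Work with one of the $n$ curves, and let $\rho=|f_t'|^2$. Subscripts on $\rho$ denote derivatives at $t=0$. From $E=\int\rho\,\Gr\rho\,d\lambda$ we get
\begin{equation}\label{E:secondE}
 \partial_t\partial_{\bar t}E=2\int\rho\,\Gr(\rho_{t\bar t})\,d\lambda+2\int\rho_t\,\bar q\,d\lambda,\qquad q=\Gr(\rho_t).
\end{equation}
By (\ref{E:commute}) and (\ref{E:green}), $\Gr(\rho_{t\bar t})=\widehat{|\xi|^2}-|\xi|^2$. The function $q$ lies in $W^{1,2}_0(\D)$ and satisfies $-q_{z\bar z}=\rho_t=\partial_z\langle\xi,f'\rangle$. Integrating by parts with each of these two expressions for $\rho_t$, we find
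\[
 \int\rho_t\,\bar q\,d\lambda=\int|q_{\bar z}|^2d\lambda=-\int\langle\xi,f'\rangle\,\overline{q_{\bar z}}\,d\lambda .
\]
By Cauchy--Schwarz this quantity is at most $\int|\langle\xi,f'\rangle|^2d\lambda\leq\int|\xi|^2\rho\,d\lambda$. The interior values of $\xi$ therefore cancel in (\ref{E:secondE}), and
\[
 \partial_t\partial_{\bar t}E\leq2\int\widehat{|\xi|^2}\,\rho\,d\lambda .
\]
Since $\sum|\xi_j|^2=n$ on $\partial\D$, summing over $j$ gives $\Lv E\leq2nA$. The bound for $\Lv P$ follows from Item (\ref{I:LA}) of Proposition \ref{P:levi}, because $\Ric$ is bounded.

As the metric is K\"ahler, we also have $\rho_t=\langle\nabla\xi,f'\rangle$ and $\rho_{t\bar t}\leq|\nabla\xi|^2+C|\xi|^2|f'|^2$. Hence
\[
 \partial_t\partial_{\bar t}N=2\int\big(\rho\rho_{t\bar t}+|\rho_t|^2\big)d\lambda
 \leq4\int|f'|^2|\nabla\xi|^2d\lambda+2C\int|\xi|^2|f'|^4d\lambda .
\]
Now $\nabla\xi_j=e_j+z\nabla e_j$, and we conclude by Cauchy--Schwarz and (\ref{E:frame}).
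\end{proof}

\subsection{The principle}
A functional $F$ on $\Dx$ will be called \emph{admissible} if it has the form
\[
 F(f)=U(f'(0))+T_\alpha(f),
\]
where $\alpha$ is a smooth closed real $(1,1)$-form and $U$ is a smooth real function on a neighbourhood of $\overline{I_x}$. A functional $F$ is \emph{sublinear} if $F-\eps P$ is bounded above for every $\eps>0$.

\begin{thm}\label{T:max}
Let $F$ be admissible and sublinear. Assume that $\Lv F\geq\Psi(F)$ on $\Dx$, where $\Psi:\R\to\R$ is continuous and $\Psi(t)/t\to+\infty$ as $t\to+\infty$. Then $F$ is bounded above and $\Psi(\sup F)\leq0$.
\end{thm}
\begin{proof}
For $0<\eps\leq1$ and $\delta>0$ put
\[
 m(\eps)=\sup(F-\eps P),\qquad m(\eps,\delta)=\sup(F-\eps P-\delta N).
\]
These numbers are finite. They are at least the value $F_0$ of $F$ on the constant disc.

Fix $\eps$. Since $F-\eps P/2$ is bounded above, there is $B$ such that $P\leq B$ wherever $F-\eps P\geq F_0-1$. Along a maximizing sequence for $m(\eps,\delta)$, both $P$ and $N$ are thus bounded. By (\ref{E:morrey}) and completeness, a subsequence converges uniformly on $\overline\D$. The densities $\alpha(f',f')$ converge pointwise and are bounded in $L^2$, so $F$ converges. The functionals $P$ and $N$ are lower semicontinuous by Fatou's lemma. Hence $m(\eps,\delta)$ is attained at some $f_\delta\in\Dx$, and $P(f_\delta)\leq B$. At $f_\delta$, Proposition \ref{P:penalties} gives
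\[
 \Psi(F)\leq\Lv F\leq\eps c_0(1+P)+\delta C_B(1+N).
\]

When $\delta\to0$ we have $m(\eps,\delta)\to m(\eps)$, and therefore
\[
 \delta N(f_\delta)\leq m(\eps)-m(\eps,\delta)\longrightarrow0 .
\]
The constant $B$ does not depend on $\delta$. Taking $\delta$ small, we obtain a disc $g_\eps$ such that
\[
 F(g_\eps)-\eps P(g_\eps)\geq m(\eps)-\eps,\qquad \Psi(F(g_\eps))\leq\eps c_0(1+P(g_\eps))+\eps .
\]
Eliminating $P(g_\eps)$, we arrive at
\begin{equation}\label{E:final}
 \Psi(F(g_\eps))\leq c_0\big(F(g_\eps)-m(\eps)\big)+(2c_0+1)\eps .
\end{equation}
As $m(\eps)\geq F_0$ and $\Psi$ is superlinear, $F(g_\eps)$ is bounded above independently of $\eps$. So is $m(\eps)\leq F(g_\eps)+\eps$. It follows that $\sup F=\lim_{\eps\to0}m(\eps)$ is finite and that $F(g_\eps)\to\sup F$. It remains to let $\eps\to0$ in (\ref{E:final}).
\end{proof}

\section{Proof of Theorem \ref{THM:schwarz}}\label{S:schwarz}

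Suppose that $M$ is hyperbolic at $x$. There are then a neighbourhood $V$ of $x$ and a constant $C$ such that every disc satisfies $(1-|z|^2)|f'(z)|\leq C$ whenever $f(z)\in V$. It follows that, for some $s_0>0$, all discs in $\Dx$ map $\{|z|^2<e^{-s_0}\}$ into $V$ with uniformly bounded derivative. By (\ref{E:profile}),
\[
 T\leq C+\int_0^{s_0}a(s)\,ds\leq C+\sqrt{s_0E}.
\]
Since $\Ric$ is bounded, $T_{\Ric}$ is sublinear.

To prove Item (\ref{I:neg}), assume that $\sup_{I_x}h<c<1$. The function
\[
 U=-(n+1)\log(1-h/c)
\]
is smooth, bounded and plurisubharmonic near $\overline{I_x}$, and $\det U''=((n+1)/c)^ne^U$. The functional $F(f)=U(f'(0))+T_{\Ric}(f)$ is admissible and sublinear. Items (\ref{I:LT}) and (\ref{I:LU}) of Proposition \ref{P:levi} give
\[
 \Lv F\geq n(n+1)\big(c^{-1}e^{F/n}-1\big).
\]
By Theorem \ref{T:max}, $\sup F\leq n\log c<0$. This is absurd, since $F$ vanishes on the constant disc.

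If $S\geq0$, then Item (\ref{I:neg}) applies to the metric $t\omega$ and the form $h=t|\cdot|^2$, for every $t>0$. So $I_x$ is unbounded, which contradicts hyperbolicity at $x$. This proves Item (\ref{I:zero}). \qed

\section{Concentration of area}\label{S:bubbles}

From now on $M$ has bounded geometry. A rational curve is a non-constant holomorphic map $\Pj^1\to M$, or its image. By (\ref{E:heinz}), its area is at least $2\pi\hbar$.

\subsection{Compactness}
By the monotonicity lemma \cite{Si}, the diameter of a compact connected holomorphic curve in $M$ is bounded in terms of its area and, when it is a disc, of the length of its boundary. A disc of bounded area has a circle of bounded length in any given concentric annulus. Thus discs of bounded area centred at $x$ map each smaller disc into a fixed compact set, and entire curves of finite area are bounded. Gromov's compactness theorem and the removal of singularities (\cite{Gr85}, \cite[Chapters 4 and 5]{MS}) therefore apply. We use them in the following form.

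\begin{thm}\label{T:gromov}
Let $g_k:\D_{R_k}\to M$ be holomorphic maps of bounded area, with $g_k(0)=x$ and $R_k\to R\in(0,\infty]$. After passing to a subsequence, there are a holomorphic map $g:\D_R\to M$, a finite set $\Sigma\subset\D_R$, and for each $z\in\Sigma$ a non-empty connected cycle $C_z$ of rational curves containing $g(z)$, such that
\begin{enumerate}
 \item $g_k\to g$ locally uniformly on $\D_R-\Sigma$;
 \item $g_k^*\alpha\to g^*\alpha+\sum_{z\in\Sigma}\big(\int_{C_z}\alpha\big)\delta_z$ weakly, for every smooth $2$-form $\alpha$;
 \item $x\in C_0$ if $0\in\Sigma$;
 \item $g$ extends to $\Pj^1$ if $R=\infty$.
\end{enumerate}
\end{thm}

\subsection{Large derivative at the centre}
For $f\in\Dx$ put $\ell(f)=\log(1+|f'(0)|^2)$.

\begin{lemma}\label{L:centre}
Let $b>0$. If no rational curve of area at most $2\pi b$ passes through $x$, then $T-b\ell$ is bounded below on $\Dx$.
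\end{lemma}
\begin{proof}
There is $R>1$ such that every holomorphic $g:\D_R\to M$ with $g(0)=x$ and $|g'(0)|=1$ has area greater than $2\pi b$. Otherwise, apply Theorem \ref{T:gromov} to a sequence of counterexamples with $R_k\to\infty$. If $0\notin\Sigma$, the limit is a rational curve through $x$. If $0\in\Sigma$, a component of $C_0$ passes through $x$. In both cases the area is at most $2\pi b$, against the hypothesis.

Let now $f\in\Dx$ and $v=f'(0)$. If $|v|>R$, rescaling shows that $a(s)\geq b$ for $s\leq\log(|v|^2/R^2)$. Hence $T(f)\geq b\log(|v|^2/R^2)$ by (\ref{E:profile}). If $|v|\leq R$, it is enough to use $T\geq0$.
\end{proof}

\subsection{A criterion for sublinearity}

\begin{lemma}\label{L:sublinear}
Let $\alpha$ be a bounded smooth closed real $(1,1)$-form. Assume either that no rational curve passes through $x$, or that $\int_C\alpha\leq0$ for every rational curve $C$ in $M$. Then $T_\alpha$ is sublinear.
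\end{lemma}
\begin{proof}
For $f\in\Dx$ put $y(s)=\int_{|z|^2<e^{-s}}\alpha(f',f')\,d\lambda$. Then $T_\alpha(f)=\int_0^\infty y(s)\,ds$, and $|y|\leq c_1a$ for a constant $c_1$. Fix $\eps>0$ and set $b=\max(\hbar,c_1/\eps)$.

We claim that there is $\delta>0$ such that, for all $f\in\Dx$ and $s\geq1$,
\begin{equation}\label{E:neck}
 a(s-1)\leq b\ \text{ and }\ a(s-1)-a(s+1)\leq\delta\quad\Longrightarrow\quad y(s)\leq\eps\hbar^2 .
\end{equation}
If not, take counterexamples $(f_k,s_k)$ with $\delta_k\to0$, and apply Theorem \ref{T:gromov} to $g_k(z)=f_k(e^{-s_k/2}z)$ on $\D_{\sqrt e}$. The area of the annulus $e^{-1}<|z|^2<e$ tends to zero. So $g$ is constant and $\Sigma$ does not meet this annulus. Therefore
\[
 0<2\pi\eps\hbar^2\leq\lim\int_{\D}g_k^*\alpha=\sum_{z\in\Sigma}\int_{C_z}\alpha .
\]
This contradicts the second hypothesis. Under the first one we have $0\notin\Sigma$, so $g\equiv x$. Each $C_z$ would then contain $x$. Hence $\Sigma$ is empty, and we have a contradiction again.

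Given $f$, let $s_1=\inf\{s\ge 0\,;\,a(s)\leq b\}$ and $s_2=\inf\{s\ge 0\,;\,a(s)\leq\hbar\}$. We estimate $y$ on the three intervals that they determine.

For $s<s_1$ we have $y\leq c_1a\leq\eps a^2$.

For $s>s_2$, the estimate (\ref{E:heinz}) gives $a(s)\leq Ce^{s_2-s}$. This range contributes a bounded amount to $T_\alpha(f)$.

Finally, $\int_{s_1+1}^\infty\big(a(s-1)-a(s+1)\big)ds\leq2b$. So the hypotheses of (\ref{E:neck}) hold on $(s_1,s_2)$ outside a set of measure at most $1+2b/\delta$. On that set $y\leq c_1b$, and elsewhere on $(s_1,s_2)$ we have $y\leq\eps\hbar^2\leq\eps a^2$.

Adding up and using (\ref{E:profile}), we get $T_\alpha\leq\eps E+C$ with $C$ independent of $f$.
\end{proof}

\subsection{Bend and break}
The degree of a rational curve $u:\Pj^1\to M$ is
\[
 \deg u=\deg u^*T_M=\frac1{2\pi}\int_{\Pj^1}u^*\Ric .
\]
The next lemma is Mori's \cite{Mo} when $M$ is projective. We include a proof that works in our setting.

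\begin{lemma}\label{L:mori}
Every rational curve in $M$ is homologous to a sum of rational curves of degree at most $n+1$.
\end{lemma}
\begin{proof}
The areas of rational curves are bounded below. So it suffices to bound the degree of a curve $u$ whose class in $H_2(M,\Z)$ is not a sum of two or more classes of rational curves. Choose the coordinate on $\Pj^1$ so that $p=u(0)$ and $q=u(\infty)$ are distinct and $u$ is an immersion at $\infty$. Let $Z$ be the connected component of $u$ in the reduced complex space of holomorphic maps $\Pj^1\to M$ sending $0$ to $p$ and $\infty$ to $q$. Deformation theory gives
\[
 \dim_uZ\geq\chi\big(u^*T_M\otimes\mathcal O(-2)\big)=\deg u-n .
\]

The group $\C^*$ acts on $Z$ by reparametrization. The maps in $Z$ have the same area and pass through $p$, so they lie in a fixed compact set. By our choice of the class, no bubbling can occur. Thus every sequence $u_k$ in $Z$ has a subsequence such that $u_k\circ\varphi_k$ converges uniformly, for suitable M\"obius maps $\varphi_k$. As $p\neq q$, the points $\varphi_k^{-1}(0)$ and $\varphi_k^{-1}(\infty)$ stay apart, and we may take $\varphi_k\in\C^*$. Consequently a $\C^*$-invariant holomorphic function on $Z$ attains its maximum modulus, and so it is constant.

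Fix charts at $p$ and $q$. Let $c_k:Z\to\C^n$ be the $k$-th Taylor coefficient at $0$. Let $\beta:Z\to\C$ be a component of the first Taylor coefficient at $\infty$, chosen so that $\beta(u)\neq0$. The maps $\beta^kc_k$ are invariant, hence constant. A map close to $u$ can be reparametrized so as to have the same value of $\beta$ as $u$, and it then has the same Taylor series at $0$. So $Z$ coincides near $u$ with the orbit of $u$, and $\deg u-n\leq1$.
\end{proof}

\section{Positive scalar curvature}\label{S:positive}

\subsection{The basic incompatibility}

\begin{prop}\label{P:incompatible}
Assume that $S+\Delta w\geq n(n+1)$, with $w$ smooth and bounded. Let $b>1$ and $\kappa=(n+1)/b$. Then the following two properties cannot both hold on $\Dx$.
\begin{enumerate}
 \item $T-b\ell$ is bounded below.
 \item $T_{\Ric-\kappa\omega}$ is sublinear.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that they do. Choose $\eta>0$ with $\kappa+\eta<n+1$, and set
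\[
 F=T_{\Ric-\kappa\omega}+T_{\ddb w}-\eta(T-b\ell).
\]
This functional is admissible. It is sublinear, because its last two terms are bounded above.

The complex Hessian of $\log(1+|v|^2)$ has determinant $(1+|v|^2)^{-n-1}$. Proposition \ref{P:levi} therefore gives
\[
 \Lv F\geq n(n+1-\kappa-\eta)+n\eta b\,\exp\Big(\frac{T_{\Ric}-(n+1)\ell}n\Big).
\]
Since $\kappa b=n+1$, we have
\[
 T_{\Ric}-(n+1)\ell=F-T_{\ddb w}+(\kappa+\eta)(T-b\ell)\geq F-C .
\]
Thus $\Lv F\geq\Psi(F)$ with $\Psi(t)=n\eta b\,e^{(t-C)/n}$. This function is everywhere positive, which contradicts Theorem \ref{T:max}.
\end{proof}

\subsection{Proof of Theorem \ref{THM:uniruled}}
After rescaling $\omega$ we may assume that $S+\Delta w\geq n(n+1)$. If no rational curve passed through $x$, Lemmas \ref{L:centre} and \ref{L:sublinear} would give both properties of Proposition \ref{P:incompatible}, say with $b=2$. So every point of $M$ lies on a rational curve.

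To bound the areas we use the Barlet space of compact $1$-cycles of $M$, see \cite{BM}. It has countably many irreducible components, and the area is locally constant on it because $\omega$ is closed. Let $V$ be an irreducible analytic subset of this space. Apply generic smoothness to the normalization of the universal family over $V$. We find a proper analytic subset of $V$ outside which either all cycles are reduced irreducible rational curves, or none is. By induction on the dimension, the rational curves of $M$ are contained in countably many irreducible analytic families $V_i$, each with rational general member.

The members of $V_i$ are connected and have a common area $C_i$, so their diameters are bounded. By Bishop's theorem, the projection from the universal family over $V_i$ to $M$ is proper. Its image $M_i$ is then an analytic subset of $M$. We have shown that $M=\bigcup M_i$, and Baire's theorem gives $M=M_i$ for some $i$. Every point of $M$ thus lies on a limit of rational curves of area $C_i$. By Gromov compactness, it lies on a rational curve of area at most $C_i$. \qed

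\subsection{Proof of Theorem \ref{THM:systole}}
Suppose that for some $b>1$ all rational curves have area greater than $2\pi b$, and put $\kappa=(n+1)/b$. By Lemma \ref{L:centre}, $T-b\ell$ is bounded below. A rational curve $C$ of degree at most $n+1$ satisfies
\[
 \int_C(\Ric-\kappa\omega)\leq2\pi(n+1)-2\pi\kappa b=0 .
\]
By Lemma \ref{L:mori}, this inequality holds for every rational curve. Lemma \ref{L:sublinear} then shows that $T_{\Ric-\kappa\omega}$ is sublinear. This contradicts Proposition \ref{P:incompatible}. \qed

\subsection{An example with a cusp}\label{SS:example}
On $\C^n$ put $s=\log|z|^2$, and define $\tau\in[0,1)$ by
\[
 |z|^2=\frac\tau{1-\tau}\exp\Big(\frac\tau{1-\tau}\Big).
\]
Then $d\tau/ds=\phi(\tau)$, where $\phi(\tau)=\tau(1-\tau)^2$. If $du/ds=\tau$, the form $\omega=\ddb u(s)$ is a smooth K\"ahler metric on $\C^n$. It is complete, since $\int^1\phi^{-1/2}d\tau$ diverges.

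By the usual formulas for such metrics, see \cite{HS}, the components of the curvature in an adapted unitary frame are linear combinations of $\phi''$, $(\phi/\tau)'$ and $(1-\phi/\tau)/\tau$. These are polynomials in $\tau$, so the curvature is bounded. The scalar curvature is
\[
 S=\frac{n(n-1)}\tau-\frac{(\tau^{n-1}\phi)''}{\tau^{n-1}}=(n+1)\big(2n-(n+2)\tau\big)>(n+1)(n-2).
\]
For $n\geq3$ it is uniformly positive, although $\C^n$ contains no rational curve.

\subsection{Laminations}
Let $X$ be a compact metric space laminated by complex manifolds. Suppose that it carries a leafwise K\"ahler metric which, together with its leafwise derivatives, is continuous on $X$. A \emph{harmonic measure} is a probability measure $m$ such that $\int\Delta u\,dm=0$ for every function $u$ with the same regularity, where $\Delta$ is taken along the leaves. When the leaves are Riemann surfaces, the relation between the sign of $\int S\,dm$ and the type of the leaves goes back to Connes and Candel, see \cite{Ca}. In any dimension we obtain the following.

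\begin{cor}\label{C:lamination}
If $\int_XS\,dm>0$ for every harmonic measure $m$, then every leaf of $X$ is covered by rational curves.
\end{cor}
\begin{proof}
Suppose that the affine space of the functions $S+\Delta u$ does not meet the open cone of positive continuous functions on $X$. The Hahn--Banach theorem then provides a harmonic measure with $\int S\,dm\leq0$, against the hypothesis. So $S+\Delta w>0$ on $X$ for some $w$. As $X$ is compact, the leaves have bounded geometry, and Theorem \ref{THM:uniruled} applies to each of them.
\end{proof}

\end{document}
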